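\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}

\title[Hermitian-Yang-Mills compactness]{Hermitian-Yang-Mills compactness over non-collapsed K\"ahler manifolds with Ricci curvature bounded below and applications}
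\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Hermitian-Yang-Mills bundles of bounded energy over polarized K\"ahler manifolds of any dimension, assuming only a lower bound on the Ricci curvature and an upper bound on the diameter. We prove a partial $C^0$ estimate for such bundles and deduce that their limits are algebraic. Along a Gromov-Hausdorff convergent sequence, the bundles subconverge in a Quot scheme to a torsion-free semistable sheaf on the limit variety, and the reflexive hull of this sheaf is polystable. The Hermitian metrics converge to a weak Hermitian-Yang-Mills metric outside a subvariety of complex codimension at least two. As applications, we compute the analytic limit from any semistable flat limit, and we quantize holomorphic Euler numbers in every rank and dimension with no $L^{n/2}$ curvature assumption.
\end{abstract}

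\maketitle

\section{Introduction}

The compactness theory of Yang-Mills connections goes back to Uhlenbeck \cite{Uh}. Over a fixed Riemannian manifold, connections of bounded energy subconverge away from a rectifiable set of codimension four \cite{Ti}, and the lost energy is carried by bubbles \cite{NV}. For Hermitian-Yang-Mills connections over a fixed projective manifold the limit is algebraic. It extends to a reflexive sheaf \cite{BS,Ti}, which is the hull of a limit taken in a Quot scheme, by J.~Li \cite{JLi} for surfaces and by Greb, Sibley, Toma and Wentworth \cite{GSTW} in general. See \cite{Kl} for varying K\"ahler metrics with bounded curvature, \cite{Zh} for K\"ahler surfaces, and \cite{XC,Ji} for existence results on a fixed singular variety.

Less is known when the base degenerates. Y.~Chen and Zhu \cite{CZ} proved an energy identity over non-collapsed degenerating Einstein 4-manifolds, and used it to compute the limit of the Euler numbers of holomorphic line bundles over K\"ahler-Einstein surfaces. In real dimension $n>4$ they assume $L^{n/2}$ bounds on the Riemannian and Yang-Mills curvatures, and they ask what happens when only the Yang-Mills energy is bounded.

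In this paper we answer that question for Hermitian-Yang-Mills connections over polarized K\"ahler manifolds, and we replace the Einstein condition by a lower Ricci bound. The result is the analogue for vector bundles of the theorems of Donaldson-Sun \cite{DS} and Liu-Sz\'ekelyhidi \cite{LS} on the algebraicity of Gromov-Hausdorff limits.

Let $X$ be a compact connected complex manifold of dimension $m\ge2$, and let $L$ be a Hermitian holomorphic line bundle whose curvature $\omega=iF_L$ is a K\"ahler form. Assume that
\begin{equation}\label{base}
\Ric(\omega)\ge-\omega,\qquad \operatorname{diam}(X,\omega)\le D.
\end{equation}
The volume is $(2\pi)^mL^m/m!\ge(2\pi)^m/m!$, so there is no collapsing. Let $(E,h)$ be a Hermitian holomorphic bundle of rank $r$ whose Chern curvature $F$ satisfies
\begin{equation}\label{hym}
i\tr_\omega F=\lambda\,\Id,\qquad \int_X|F|^2\,dV\le Y,
\end{equation}
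where $\lambda$ is a constant. Then the Chern connection is Yang-Mills, and $|\lambda|$ is bounded in terms of $m$ and $Y$. The dual bundle $E^*$ satisfies \eqref{hym} with constant $-\lambda$.

Replace $(L,\omega)$ by $(L^{k_1},k_1\omega)$, where $k_1=k_1(m,D)$ is given by \cite{LS}. Then $L$ embeds $X$ in a projective space $\PP^N$, and every Gromov-Hausdorff limit is a normal projective variety $W\subset\PP^N$; see Theorem \ref{LSthm}. This replacement changes $D$ and $Y$ by bounded factors, and we assume throughout that it has been made.

Write $E(k)=E\otimes L^k$. Let $(s_a)$ and $(t_b)$ be $L^2$-orthonormal bases of $H^0(X,E(k))$ and $H^0(X,E^*(k))$. The Bergman endomorphism of $E$ is $B_k(E)=\sum_a s_a\otimes s_a^*$. For sets $I,J$ of $r$ indices let $s_I,t_J$ be the corresponding wedge products, and put
\[
f_{IJ}=\det\big(t_b(s_a)\big)_{a\in I,\,b\in J}\in H^0(X,L^{2rk}).
\]
Since $|f_{IJ}|=|s_I||t_J|$, the Cauchy-Binet formula gives
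\[
\Phi_k:=\det B_k(E)\,\det B_k(E^*)=\sum_{I,J}|f_{IJ}|^2 .
\]
Our first result is an a priori estimate, with no small energy hypothesis.

\begin{thm}[Partial $C^0$ estimate]\label{apriori}
There are constants $k_0,C,C_k$ and numbers $\varepsilon_k\to0$, depending only on $m,D,r,Y$ and the indicated index, such that \eqref{base} and \eqref{hym} imply the following.
\begin{itemize}
\item[(1)] For every $k\ge1$,
\[
B_k(E)\le Ck^m\,\Id,\qquad \int_X\big|(2\pi/k)^mB_k(E)-\Id\big|\,dV\le\varepsilon_k .
\]
\item[(2)] For $k\ge k_0$ we have $\Phi_k>0$, $\;C_k^{-1}\le\sup\Phi_k\le C_k$, and $B_k(E)\ge C_k^{-1}\Phi_k\,\Id$.
\item[(3)] Let $k\ge k_0$, $x\in X$ and $\delta=\Phi_k(x)^{1/2}$. Then $r$ of the sections $s_a$ form a frame over the ball $B(x,\delta/C_k)$. Its Gram matrix $H$ and connection form $\theta$ satisfy
\[
C_k^{-1}\delta^2\le H\le C_k,\qquad|\theta|\le C_k\delta^{-2}.
\]
Moreover $\int_{B(x,\rho)}|F|^2dV\le C_k\delta^{-4}\rho^{2m-2}$ for $\rho\le\delta/C_k$.
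\end{itemize}
\end{thm}

Now consider a sequence $(X_j,L_j,\omega_j,E_j,h_j)$ satisfying \eqref{base} and \eqref{hym}. We shall see that, along a subsequence, the Hilbert polynomial $P$ of $E_j$ is constant. For $k\ge k_0$, a basis of $H^0(X_j,E_j(k))$ presents $E_j$ as a quotient of $\cO_{\PP^N}(-k)^{\oplus P(k)}$. We say that $E_j$ \emph{converges to a sheaf $\cF$ in these bases} if the corresponding points of the Quot scheme converge to a quotient isomorphic to $\cF$.

The forms $\omega_j$ converge to a positive current $\omega_\infty$ on $W$ with continuous local potentials. It need not be smooth anywhere, so the limit equation has to be stated weakly. For a continuous function $u$, let $\ddb u\wedge\omega_\infty^{m-1}$ denote the distribution $\chi\mapsto\int u\,\ddb\chi\wedge\omega_\infty^{m-1}$.

\begin{defn}\label{weak}
A continuous Hermitian metric on a holomorphic bundle over an open subset of $W^{\reg}$ is \emph{weakly Hermitian-Yang-Mills} with constant $\lambda$ if, for every local holomorphic frame $e_1,\dots,e_r$ and every $p\le r$,
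\[
\ddb\log|e_1\wedge\dots\wedge e_p|^2\wedge\omega_\infty^{m-1}\ge-\frac{p\lambda}{m}\,\omega_\infty^m,
\]
with equality for $p=r$.
\end{defn}

For smooth data this is the equation in \eqref{hym}. Indeed, the case $p=1$ gives $i\tr_\omega F\le\lambda\,\Id$, and the case $p=r$ gives equality of the traces.

\begin{thm}[Compactness]\label{main}
After passing to a subsequence, $X_j$ converges to a normal projective variety $W$, and there are torsion-free sheaves $\cF,\cF'$ of rank $r$ on $W$ with the following properties for every $k\ge k_0$.
\begin{itemize}
\item[(1)] In $L^2$-orthonormal bases of sections of $E_j(k)$ and $E_j^*(k)$, the bundles $E_j$ and $E_j^*$ converge to $\cF$ and $\cF'$. Moreover $\cF'^{**}=\cF^*$.
\item[(2)] The set $Z\subset W$ where $\cF$ or $\cF'$ is not locally free is algebraic of codimension at least two. The functions $\Phi_k$ of $E_j$ converge uniformly to a continuous function on $W$ whose zero set is exactly $Z$.
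\item[(3)] On $W\setminus Z$ the metrics $h_j$ converge locally uniformly, in holomorphic frames, to a metric $h$ on $\cF$. It is locally Lipschitz for the limit distance, and weakly Hermitian-Yang-Mills on $W^{\reg}\setminus Z$. On any open subset of $W^{\reg}\setminus Z$ where $\omega_j$ converges smoothly, so does $h_j$.
\item[(4)] The sheaf $\cF$ is slope semistable, with the same slope as $E_j$. Its reflexive hull $\cE=\cF^{**}$ is slope polystable.
\end{itemize}
\end{thm}

By (2) and Theorem \ref{apriori}(3), the bubbling of the connections is confined to $Z$. This holds even at points where $W$, or its metric, is singular. If the $\omega_j$ are K\"ahler-Einstein, they converge smoothly on $W^{\reg}$ by \cite{DS}, and then $\cE$ is the Uhlenbeck limit of the bundles $E_j$.

As a first application, the analytic limit can be computed by algebraic geometry. For a semistable sheaf $\cG$, let $\gr\cG$ be the graded sheaf of a Jordan-H\"older filtration for slope stability.

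\begin{thm}\label{determined}
Suppose that, in some other bases of $H^0(X_j,E_j(k))$, the bundles $E_j$ converge to a torsion-free slope semistable sheaf $\cG$ on $W$. Then $\cE\cong(\gr\cG)^{**}$. If $\cG$ is slope stable, then $\cF\cong\cG$.
\end{thm}

The second application extends the quantization of Euler numbers in \cite{CZ}.

\begin{thm}\label{euler}
Let $\cQ=\cE/\cF$, a coherent sheaf supported in $Z$. For every integer $l$ and all large $j$,
\[
\chi(X_j,E_j(l))=\chi(W,\cE(l))-\chi(W,\cQ(l)),
\]
\[
h^0(X_j,E_j(l))\le h^0(W,\cF(l))\le h^0(W,\cE(l)).
\]
The first inequality is an equality for $l\ge k_0$. If $m=2$, then
\[
\chi(X_j,E_j)=\chi(W,\cE)-\operatorname{length}\cQ .
\]
\end{thm}

\begin{rem}
The factor $\Phi_k$ in Theorem \ref{apriori} cannot be replaced by a constant. Let stable bundles on a fixed surface degenerate to a stable sheaf which is not locally free. Then $\inf\Phi_k\to0$ by Theorems \ref{main} and \ref{determined}, so a uniform lower bound on $B_k$ fails for $E_j$ or for $E_j^*$.
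\end{rem}

\begin{rem}
The question in \cite{CZ} concerns all Yang-Mills connections over all non-collapsed Einstein manifolds. We do not treat non-integrable connections or non-K\"ahler bases. We also do not compute the amount of energy that concentrates on $Z$.
\end{rem}

We now describe the proof. The usual approach to Yang-Mills compactness rests on a monotonicity formula and on Coulomb gauges, and \eqref{base} provides neither. We use instead that the Laplacian of $\log|s|^2$, for a holomorphic section $s$, is bounded below in terms of $\lambda$ alone. The heat kernel then bounds the \emph{operator norm} of $B_k$, and the constant is asymptotically sharp at most points. Riemann-Roch computes the integral of the \emph{trace} of $B_k$. The two are compatible only if all $r$ eigenvalues are close to the upper bound on most of $X$. Pairing sections of $E$ with sections of $E^*$ converts this into the algebraic lower bound $\Phi_k$.

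Several ingredients have earlier sources. Combining a pointwise upper bound with a dimension count is familiar from local holomorphic Morse inequalities \cite{Be}. The limit of the graded spaces of sections is taken as in \cite{DS}, and it is identified with a Quot limit by comparing Hilbert polynomials, as in \cite{JLi,GSTW}. The gradient bound is the bundle version of Calabi's third order estimate; see e.g.\ \cite{CPY}. Stability is proved by adapting the Chern-Weil argument for subsheaves \cite{Ko,UY}.

\textbf{Notation.} We write $\Delta=\tr_\omega\ddb$, which is half the Riemannian Laplacian, and $dV=\omega^m/m!$. The $L^2$ norm is $\|\cdot\|$. Positive constants $c,C$ depend only on $m,D,r,Y$ and may change from line to line; a subscript indicates further dependence. Degrees are taken with respect to $\cO(1)$, so that $\lambda=m\mu/L^m$, where $\mu=\deg E/r$ is the slope.

Section \ref{appl} derives the applications from Theorem \ref{main}. Section \ref{prelim} collects background results. Theorems \ref{apriori} and \ref{main} are proved in Section \ref{proofs}.

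\section{Algebraic and topological applications}\label{appl}

This section uses only the statement of Theorem \ref{main}.

\subsection{Algebraic determination of the limit}

We use elementary modifications in the manner of Langton \cite{Lt}. A torsion-free sheaf on $W$ is regarded as a pure $m$-dimensional sheaf on $\PP^N$. Its semistability is then measured by the slope $\hat\mu$ of the Hilbert polynomial, and its Jordan-H\"older factors are unique up to sheaves of dimension at most $m-2$ \cite[Section 1.6]{HL}.

\begin{proof}[\textbf{Proof of Theorem \ref{determined}}]
In the product of the Quot scheme with itself, the pairs of isomorphic quotient sheaves form a constructible set, being the image of a scheme of isomorphisms. The pair of limits $(\cF,\cG)$ lies in its closure. Hence there are a discrete valuation ring $R$ with uniformizer $\tau$, and $R$-flat sheaves $\cA,\cB$ on $\PP^N_R$, which have the same generic fibre and have special fibres $\cF,\cG$. After multiplying by a power of $\tau$ we may assume $\cA\subset\cB$ and $\cA\not\subset\tau\cB$.

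Put $\cA_i=\cB\cap\tau^{-i}\cA$, so that $\cA_0=\cA$ and $\cA_i=\cB$ for large $i$. Let $\mathcal I$ and $\mathcal K$ be the image and kernel of the map $\cA_i/\tau\cA_i\to\cG$. Since $\tau\cA_{i+1}=\cA_i\cap\tau\cB$, there are exact sequences
\[
0\to\mathcal K\to\cA_i/\tau\cA_i\to\mathcal I\to0,\qquad
0\to\mathcal I\to\cA_{i+1}/\tau\cA_{i+1}\to\mathcal K\to0 .
\]
Suppose that $\cA_i/\tau\cA_i$ is pure and semistable, as it is for $i=0$. The sheaf $\mathcal I$ is a quotient of it and a subsheaf of $\cG$. So $\mathcal I$ and $\mathcal K$ are zero or semistable with the slope of $\cG$. Therefore $\cA_{i+1}/\tau\cA_{i+1}$ is pure and semistable, with the same Jordan-H\"older factors as $\cA_i/\tau\cA_i$. By induction $(\gr\cF)^{**}\cong(\gr\cG)^{**}$. The left side is $\cE$, because $\cE$ is polystable.

If $\cG$ is stable, the non-zero map $\cF\to\cG$ has rank $r$, and so is injective. It is an isomorphism because the Hilbert polynomials agree.
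\end{proof}

\subsection{Quantization of Euler numbers}

\begin{proof}[\textbf{Proof of Theorem \ref{euler}}]
The sheaves $E_j$ and $\cF$ have the same Hilbert polynomial, so the identity follows from $0\to\cF\to\cE\to\cQ\to0$. The first inequality is the semicontinuity of $h^0$ on the Quot scheme, and the second follows from $\cF\subset\cE$. For $l\ge k_0$, both $h^0(X_j,E_j(l))$ and $h^0(W,\cF(l))$ equal $P(l)$, by Lemma \ref{bounded} and Step 6 of Section \ref{proofs}. If $m=2$, then $Z$ is finite and $\chi(W,\cQ)$ is the length of $\cQ$.
\end{proof}

For line bundles over K\"ahler-Einstein surfaces with $\Ric=\pm\omega$, \cite[Theorem 1.2]{CZ} gives
\[
\lim_{j\to\infty}\chi(X_j,E_j)=\chi(W,E_\infty)-\sum_x\mu_{W,x}(E_\infty)+\sum\bar\chi .
\]
Here $E_\infty$ is the limit orbifold bundle, and the rational numbers $\mu_{W,x}$ are the corrections in the orbifold Riemann-Roch formula. The last sum consists of Chern-Weil integrals over the ALE bubbles.

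\begin{cor}
In this situation $\sum_x\mu_{W,x}(E_\infty)-\sum\bar\chi=\operatorname{length}\cQ$. In particular the total correction is a non-negative integer, and it vanishes if and only if $\cF$ is reflexive.
\end{cor}

\begin{proof}
Outside a finite set, $E_\infty$ and $(\cE,h)$ are smooth limits of the same sequence of connections, and hence are isomorphic. The sheaf of sections of $E_\infty$ is reflexive, so it is isomorphic to $\cE$. Now compare the formula above with Theorem \ref{euler}.
\end{proof}

\section{Some preliminaries on non-collapsed K\"ahler manifolds and Hermitian-Yang-Mills bundles}\label{prelim}

\subsection{Limits of polarized K\"ahler manifolds}

We use the following standard consequences of \eqref{base}; see \cite{PLi}. They are volume comparison, the mean value inequality for subsolutions, and the Li-Yau bounds for the heat kernel. We also have, as in \cite[Proposition 2.1]{DS},
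\begin{equation}\label{grad}
|\sigma|+|\nabla\sigma|\le C_l\|\sigma\|\qquad\text{for }\sigma\in H^0(X,L^l).
\end{equation}
The next theorem is \cite[Theorems 1.1 and 1.2]{LS}. We state it in the form in which it is proved there, following \cite{DS}.

\begin{thm}\label{LSthm}
There is $k_1=k_1(m,D)$ such that the following holds after replacing $(L,\omega)$ by $(L^{k_1},k_1\omega)$. An orthonormal basis $\sigma_0,\dots,\sigma_N$ of $H^0(X,L)$ defines an embedding $T:X\to\PP^N$, and $w=\sum|\sigma_i|^2\ge c$. Any sequence satisfying \eqref{base} has a subsequence with $N$ constant which converges to a metric space $X_\infty$ in the Gromov-Hausdorff sense. The maps $T_j$ converge uniformly to a homeomorphism from $X_\infty$ onto a normal projective variety $W\subset\PP^N$, and $T_j(X_j)\to W$ as algebraic cycles.
\end{thm}

We identify $X_j$ with $T_j(X_j)$ and $X_\infty$ with $W$. Convergence of points $x_j\to x$ then has the same meaning in $\PP^N$ as in the Gromov-Hausdorff sense. We record three consequences.

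\begin{itemize}
\item[(P1)] The metric of $L_j$ is $w_j$ times the Fubini-Study metric, and $\omega_j=\omega_{\FS}-\ddb\log w_j$. By \eqref{grad}, $\omega_{\FS}\le C\omega_j$, and $w_j$ subconverges uniformly to a positive continuous function. This defines a metric on $\cO_W(1)$, whose curvature is $\omega_\infty$.
\item[(P2)] Near a point of $W^{\reg}$, a linear projection to $\mathbb C^m$ has degree one on $W$, and hence on $X_j$ for large $j$. It gives common holomorphic coordinates on $W$ and $X_j$. In them $\omega_j$ is bounded below by a fixed Euclidean form, and the potentials of $\omega_j$ converge uniformly. Hence $\omega_j^p\to\omega_\infty^p$ weakly for every $p$, by \cite{BT}.
\item[(P3)] By \eqref{grad}, a bounded sequence $\sigma_j\in H^0(X_j,\cO(l))$ subconverges uniformly to a continuous section of $\cO_W(l)$. The limit is holomorphic on $W^{\reg}$, hence on $W$ by normality. It is zero only if $\|\sigma_j\|\to0$.
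\end{itemize}

\subsection{Three Bochner formulas}

Let $V$ be a Hermitian holomorphic bundle with $i\tr_\omega F_V=\kappa\,\Id$. For $V=E(k)$ we have $\kappa=\lambda+mk$. A holomorphic section $s$ satisfies $\Delta|s|^2=|\nabla s|^2-\kappa|s|^2$. If $\kappa<0$ there is no non-zero global section. If $\kappa\ge0$, then
\begin{equation}\label{logsub}
\Delta\log(|s|^2+\epsilon)\ge-\kappa\qquad\text{for all }\epsilon>0 .
\end{equation}

Let $e_1,\dots,e_p$ be a local holomorphic frame of a subbundle of $V$, and let $\pi$ be the orthogonal projection onto it. The Gauss-Codazzi equation \cite{Ko} gives
\begin{equation}\label{gauss}
\ddb\log|e_1\wedge\dots\wedge e_p|^2\wedge\omega^{m-1}=-\frac{p\kappa}{m}\,\omega^m+\eta\wedge\omega^{m-1}.
\end{equation}
Here $\eta$ is a semipositive $(1,1)$-form which does not depend on $\omega$. Its trace with respect to any Hermitian metric on the base is $|\bar\partial\pi|^2$, computed in that metric.

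\begin{lem}\label{calabi}
Let $\theta$ be the connection form of a local holomorphic frame of $V$, viewed as a section of $\Lambda^{1,0}\otimes\operatorname{End}V$. Then $|\nabla\theta|\ge|F_V|$ and
\[
\Delta|\theta|^2=|\nabla\theta|^2+\Ric(\theta,\theta)\ge|\nabla\theta|^2-|\theta|^2 .
\]
\end{lem}

\begin{proof}
We compute in normal coordinates, summing over repeated indices. Since $\bar\partial\theta=F_V$, we have $\nabla_{\bar q}\theta_a=-F_{a\bar q}$, which gives the first claim. The Bianchi identity gives
\[
\nabla_q\nabla_{\bar q}\theta_a=-\nabla_qF_{a\bar q}=-\nabla_aF_{q\bar q}=0 .
\]
The commutator $\nabla_{\bar q}\nabla_q-\nabla_q\nabla_{\bar q}$ acts by $\Ric$ on $\Lambda^{1,0}$. It acts by zero on $\operatorname{End}V$, because $\tr_\omega F_V$ is scalar. Thus $\nabla_{\bar q}\nabla_q\theta=\Ric(\theta)$, and the formula follows by expanding $\Delta|\theta|^2$.
\end{proof}

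\subsection{Bounded families}

We need two boundedness theorems.
\begin{itemize}
\item[(B1)] Consider slope semistable reflexive sheaves on the fibres of a smooth polarized projective family of finite type. Those for which the three leading coefficients of the Hilbert polynomial are fixed form a bounded family \cite{Ma}, \cite[Section 4]{La}.
\item[(B2)] The pure sheaves on $\PP^N$ with a fixed Hilbert polynomial which are semistable for $\hat\mu$ form a bounded family \cite[Theorem 3.3.7]{HL}.
\end{itemize}
A bounded family has finitely many Hilbert polynomials and bounded Castelnuovo-Mumford regularity.

\begin{lem}\label{bounded}
Under \eqref{base} and \eqref{hym}, the sheaves $\cO_X$, $E$ and $E^*$ have finitely many possible Hilbert polynomials. For $k\ge C$, their twists by $L^k$ are globally generated and have no higher cohomology.
\end{lem}

\begin{proof}
Volume comparison bounds the degree $L^m$, and \eqref{grad} bounds $N$. Smooth subvarieties of $\PP^N$ of bounded degree lie in finitely many smooth families. So the intersection numbers of $L$ with the Chern classes of $X$ are bounded.

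By Chern-Weil theory, the energy bounds $c_1(E)L^{m-1}$, $c_1(E)^2L^{m-2}$ and $\operatorname{ch}_2(E)L^{m-2}$. The Hodge index theorem then bounds $c_1(E)c_1(X)L^{m-2}$. By Riemann-Roch, the three leading coefficients of $\chi(E(k))$ take finitely many values. The bundle $E$ is semistable by the Kobayashi-L\"ubke theorem \cite{Ko}, so (B1) applies. The same argument works for $E^*$ and $\cO_X$.
\end{proof}

\begin{lem}\label{samepoly}
If the Hilbert polynomial of $X_j$ is constant, then it is also that of $W$.
\end{lem}

\begin{proof}
Fix a large $l$. By (P3), $h^0(X_j,\cO(l))\le h^0(W,\cO(l))$. Conversely, $H^0(W,\cO(l))$ has a basis consisting of polynomials, and these remain linearly independent on $X_j$ for large $j$.
\end{proof}

\section{Hermitian-Yang-Mills compactness over non-collapsed degenerating K\"ahler manifolds}\label{proofs}

\subsection{The a priori estimates}

Let $p_t(x,y)$ be the heat kernel of $\partial_t-\Delta$. Define the entropy
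\[
\cN(x,t)=\int_Xp_t(x,\cdot)\log p_t(x,\cdot)\,dV+m\log(2\pi t)+m .
\]
On flat $\mathbb C^m$ we have $p_t=(2\pi t)^{-m}e^{-d^2/2t}$, and $\cN=0$.

\begin{lem}\label{upper}
For every $k\ge1$ and $x\in X$,
\[
(2\pi/k)^mB_k(E)(x)\le e^{\lambda/k+\cN(x,1/k)}\,\Id .
\]
\end{lem}

\begin{proof}
Let $s\in H^0(X,E(k))$ be non-zero, so that $\kappa=\lambda+mk\ge0$. By \eqref{logsub},
\begin{equation}\label{heat}
\log(|s|^2+\epsilon)(x)\le\int_Xp_t(x,\cdot)\log(|s|^2+\epsilon)\,dV+\kappa t .
\end{equation}
Jensen's inequality for the probability measure $p_t\,dV$ gives
\[
\int_Xp_t\log\frac{|s|^2+\epsilon}{p_t}\,dV\le\log\int_X(|s|^2+\epsilon)\,dV .
\]
Let $\epsilon\to0$ and take $t=1/k$. Then $\kappa t=m+\lambda/k$, and we obtain
\[
\log|s(x)|^2\le\log\|s\|^2+\cN(x,1/k)+m\log(k/2\pi)+\lambda/k .
\]
The operator norm of $B_k(E)(x)$ is the supremum of $|s(x)|^2/\|s\|^2$.
\end{proof}

\begin{lem}\label{entropy}
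We have $\cN(x,t)\le C$ for $0<t\le1$. As $t\to0$, the integral $\int_X|e^{\cN(\cdot,t)}-1|\,dV$ tends to zero, uniformly under \eqref{base}.
\end{lem}

\begin{proof}
The first claim follows from the bound $p_t\le Ct^{-m}$. For the second, take any $X_j$ and $t_j\to0$. We may assume that $X_j\to X_\infty$. By \cite{CC}, the volume measures converge, and the set $G\subset X_\infty$ of points with Euclidean volume density has full measure.

Let $x_j\to x\in G$. By volume convergence and Bishop-Gromov comparison, for each $R$ the ball $B(x_j,R\sqrt{t_j})$ has volume ratio tending to one. By volume rigidity, $(X_j,t_j^{-1}\omega_j,x_j)$ converges to Euclidean space. The heat kernels converge locally uniformly \cite[Theorem 3.3]{AHT}, and the Gaussian upper bound controls the tails of $\int p\log p$. Hence $\cN(x_j,t_j)\to0$.

Fix a compact set $K\subset G$ and $\epsilon>0$. It follows that, for large $j$, we have $|\cN(\cdot,t_j)|<\epsilon$ at all points of $X_j$ within a fixed small distance of $K$. If $K$ has almost full measure, so do these subsets of $X_j$. Since $e^{\cN}$ is bounded, the claim follows.
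\end{proof}

\begin{lem}\label{small}
If $f\in H^0(X,L^l)$ and $\|f\|=1$, then $\vol\{|f|<\delta\}\le C_l/|\log\delta|$ for $0<\delta<1/2$.
\end{lem}

\begin{proof}
By \eqref{grad}, $u=\log|f|^2-C_l$ is non-positive for a suitable $C_l$, and its maximum is bounded below. Apply \eqref{heat} at a maximum point, with $t=1$ and $\kappa=ml$. Since $p_1\ge c$, we get $\int_X|u|\,dV\le C_l$. The claim follows from Chebyshev's inequality.
\end{proof}

\begin{lem}\label{frame}
Suppose that $|f_{IJ}(x)|=\delta>0$. Then the conclusions of Theorem \ref{apriori}(3) hold for this $\delta$ and the sections $s_a$, $a\in I$.
\end{lem}

\begin{proof}
All constants here may depend on $k$. By Lemmas \ref{upper} and \ref{entropy}, the sections $s_a$ and $t_b$ are uniformly bounded. So $\delta\le C$. By \eqref{grad}, $|f_{IJ}|\ge\delta/2$ on $B(x,8\rho_0)$, where $\rho_0=c\delta$. On this ball $H\le C$ and $\det H=|s_I|^2\ge c\delta^2$. Hence $H\ge c\delta^2$.

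Multiply $\Delta|s_a|^2=|\nabla s_a|^2-\kappa|s_a|^2$ by the square of a Lipschitz cutoff function and integrate by parts. This shows that the average of $|\nabla s_a|^2$ over $B(x,4\rho_0)$ is at most $C\delta^{-2}$. Now $\nabla s_a=\theta s_a$, so
\[
\sum_{a\in I}|\nabla s_a|^2\ge c\delta^2|\theta|^2 .
\]
Thus the average of $|\theta|^2$ is at most $C\delta^{-4}$. By Lemma \ref{calabi} and the mean value inequality, $|\theta|\le C\delta^{-2}$ on $B(x,2\rho_0)$.

Finally let $\rho\le\rho_0$. Choose a cutoff $\chi$ supported in $B(x,2\rho)$, equal to one on $B(x,\rho)$, with $|\nabla\chi|\le C/\rho$. Lemma \ref{calabi} gives
\[
\int\chi^2|F_{E(k)}|^2\le\int\chi^2|\nabla\theta|^2\le C\int(|\nabla\chi|^2+\chi^2)|\theta|^2\le C\delta^{-4}\rho^{2m-2}.
\]
Since $F_{E(k)}-F$ is bounded, the same estimate holds for $F$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{apriori}}]
Put $b_k=(2\pi/k)^mB_k(E)$ and $u_k=e^{\lambda/k+\cN(\cdot,1/k)}$. By Lemmas \ref{upper} and \ref{entropy}, $b_k\le u_k\,\Id\le C\,\Id$, and $u_k\to1$ in $L^1$ uniformly. By Lemma \ref{bounded}, for large $k$,
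\[
\int_X\tr b_k\,dV=(2\pi/k)^m\chi(E(k))=r\vol(X)+O(1/k),
\]
with a uniform error. The endomorphism $u_k\,\Id-b_k$ is non-negative, so its norm is at most its trace. Therefore
\[
\int_X|b_k-\Id|\,dV\le C\int_X|u_k-1|\,dV+C/k .
\]
This proves (1).

Apply (1) to both $E$ and $E^*$. If $k_0$ is large and $k\ge k_0$, there is a point where both normalized Bergman endomorphisms are at least $\frac12\Id$. This bounds $\sup\Phi_k$ from below. The upper bound follows from (1), and $\Phi_k>0$ by global generation. Of the $2r$ eigenvalues whose product is $\Phi_k$, each is at most $C_k$. So each is at least $C_k^{-1}\Phi_k$. This proves (2).

The number of pairs $(I,J)$ is at most $C_k$, so at any point one of them has $|f_{IJ}|^2\ge C_k^{-1}\Phi_k$. Thus (3) follows from Lemma \ref{frame}.
\end{proof}

\subsection{The limit sheaf}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Pass to a subsequence as in Theorem \ref{LSthm}, along which the Hilbert polynomials of $X_j$, $E_j$ and $E_j^*$ are constant. Then $\mu$ and $\lambda$ are constant too. Let $k_*$ be the constant $k_0$ obtained in the proof of Theorem \ref{apriori}, taken large enough for Lemma \ref{bounded}. It will be increased in Step 6.

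\medskip
\noindent\textbf{Step 1: The module of limit sections.}
For each $l\ge k_*$, choose orthonormal bases of $H^0(X_j,E_j(l))$ and $H^0(X_j,E_j^*(l))$. They identify these spaces with fixed vector spaces $M_l$ and $M'_l$, where $\dim M_l=P(l)$. For $s\in M_l$, write $s_j$ for the corresponding section over $X_j$, and similarly for $t\in M_l'$. By Theorem \ref{apriori}(1),
\begin{equation}\label{supb}
|s_j|\le C_l\|s\| .
\end{equation}

Multiplication by the homogeneous coordinates is given by uniformly bounded matrices. After taking a diagonal subsequence, all these matrices converge. This makes $M=\bigoplus M_l$ and $M'=\bigoplus M_l'$ graded modules over $S=\mathbb C[x_0,\dots,x_N]$. By (P3), we may also assume that, for $s\in M_l$ and $t\in M'_{l'}$, the sections $t_j(s_j)$ converge uniformly to a section
\[
t(s)\in H^0(W,\cO(l+l')).
\]
This pairing is $S$-bilinear.

By Theorem \ref{apriori}(2), we may fix index sets $I,J$ in degree $k_*$ such that $f_j=f_{IJ,j}$ satisfies $\|f_j\|\ge c$. Define
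\[
\iota:M\to\bigoplus_lH^0(W,\cO(l+k_*))^{\oplus r},\qquad \iota(s)=(t_b(s))_{b\in J}.
\]
We claim that $\iota$ is injective. Let $s\in M_l$ with $\|s\|=1$. The sections $t_{b,j}$ are bounded and $|f_j|\le C|t_{J,j}|$. So Cramer's rule gives
\[
|f_j|\,|s_j|\le C\sum_{b\in J}|t_{b,j}(s_j)| .
\]
By \eqref{supb} and Lemma \ref{small}, there is $\delta_l>0$ such that the set $\{|f_j|<\delta_l\}$ carries at most half of $\int|s_j|^2$. Hence $\sum_b\|t_{b,j}(s_j)\|\ge c_l$, and $\iota(s)\ne0$ by (P3).

It follows that $M$ is finitely generated. Its associated sheaf $\cF$ is a subsheaf of $\cO_W(k_*)^{\oplus r}$, so it is torsion-free, and it has Hilbert polynomial $P$. By Lemma \ref{samepoly}, $\cF$ has rank $r$ and the same degree as $E_j$. In the same way $M'$ defines a torsion-free sheaf $\cF'$ of rank $r$ and degree $-\deg\cF$.

Call $k\ge k_*$ \emph{admissible} if, for all $l\ge k$, we have $M_l=H^0(W,\cF(l))$ and $M'_l=H^0(W,\cF'(l))$, and these spaces generate $\cF(l)$ and $\cF'(l)$. All large $k$ are admissible. In Steps 2 to 5 we fix an admissible $k$.

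\medskip
\noindent\textbf{Step 2: Convergence in the Quot scheme.}
Let $(s_a)$ be the chosen basis of $M_k$. The sections $s_{a,j}$ define quotients $q_j:\cO(-k)^{\oplus P(k)}\to E_j$, and the $s_a$ define a quotient $q$ onto $\cF$. Let $\hat q$ be any subsequential limit of $q_j$ in the Quot scheme.

For large $l$, the degree $l$ part of $\ker\hat q$ is the limit, in a Grassmannian, of the degree $l$ parts of $\ker q_j$. Its elements are therefore limits of tuples of polynomials $(p_{a,j})$ with $\sum_ap_{a,j}s_{a,j}=0$. Such a limit $(p_a)$ satisfies $\sum_ap_as_a=0$ in $M_l$. Thus $q$ factors through $\hat q$. The two quotients have the same Hilbert polynomial, so $\hat q=q$. Hence $E_j$ converges to $\cF$, and likewise $E_j^*$ converges to $\cF'$.

\medskip
\noindent\textbf{Step 3: The singular set.}
The pairing induces a map $\cF'\to\cF^*$. It is generically an isomorphism, because $\lim f_j\neq0$. It is injective since $\cF'$ is torsion-free. The two sheaves have the same degree, so the cokernel is supported in codimension at least two. This gives $\cF'^{**}=\cF^*$, and completes the proof of (1) for admissible $k$.

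A torsion-free sheaf on a normal variety is locally free in codimension one, so $Z$ has codimension at least two. The sections $f_{IJ,j}$ of level $k$ converge uniformly to $f_{IJ}=\det(t_b(s_a))$. We must show that $Z$ is their common zero set.

Suppose that $f_{IJ}(x)\ne0$. Near $x$, the map $\cO^{\oplus r}\to\cF(k)$ given by $(s_a)_{a\in I}$ is split by $(t_b)_{b\in J}$. The complementary summand is torsion-free of rank zero, hence zero. So $\cF$ is free at $x$, and by symmetry so is $\cF'$.

Conversely let $x\notin Z$. Since $k$ is admissible, there are $I,J$ such that $(s_a)_{a\in I}$ and $(t_b)_{b\in J}$ are frames near $x$. The pairing is perfect in codimension one, so near $x$ the zero set of $f_{IJ}$ has codimension at least two. The zero set of a single function has pure codimension one, so it is empty. This proves (2).

\medskip
\noindent\textbf{Step 4: The limit metric.}
Let $x\notin Z$ and choose $I,J$ with $f_{IJ}(x)\ne0$. By Lemma \ref{frame}, the sections $s_{a,j}$, $a\in I$, form frames on balls of a fixed radius about points $x_j\to x$. Their Gram matrices $H_j$ are uniformly bounded, uniformly positive and uniformly Lipschitz. After a further subsequence, they converge uniformly to a Lipschitz matrix $H$. We use $H$, and the limit metric on $\cO_W(1)$, to define $h$ near $x$.

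For $s\in M_l$, the coefficients of $s_j$ in the frame $(s_{a,j})$ are found by applying the inverse of the matrix $(t_{b,j}(s_{a,j}))$ to the vector $(t_{b,j}(s_j))$. So they converge uniformly to the coefficients of $s$ in the frame $(s_a)$, and $|s_j|\to|s|_h$. Therefore $h$ does not depend on the frame. By \eqref{supb},
\begin{equation}\label{limitb}
|s|_h\le C_l\|s\|\qquad\text{on }W\setminus Z,\quad\text{for all }s\in M_l .
\end{equation}

Near a point of $W^{\reg}\setminus Z$, identify $X_j$ with $W$ by (P2). Identify $E_j$ with $\cF$ by the frames above, divided by the $k$-th power of a homogeneous coordinate. Then $h_j\to h$ uniformly, and $\omega_j^p\to\omega_\infty^p$ weakly. Passing to the limit in \eqref{gauss}, where $\eta=0$ for $p=r$, shows that $h$ satisfies Definition \ref{weak}.

If $\omega_j$ converges smoothly, then \eqref{hym} expresses $\Delta H_j$ in terms of $H_j^{\pm1}$ and $dH_j$, which are bounded. Elliptic regularity then gives smooth convergence. This proves (3).

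\medskip
\noindent\textbf{Step 5: Stability.}
Let $\cG\subset\cF$ be a saturated subsheaf of rank $p$, where $0<p<r$. Let $U$ be the part of $W^{\reg}\setminus Z$ where $\cF/\cG$ is locally free. The complement $W\setminus U$ is algebraic of codimension at least two. Choose $l\ge k$ with $\lambda+ml>0$ such that $\cG(l)$ is generated by global sections $g_1,\dots,g_n$. These belong to $M_l$. Put
\[
u=\log\sum_{|K|=p}|g_K|_h^2,
\]
where the $g_K$ are the wedge products. This function is continuous on $U$, and it is bounded above by \eqref{limitb}.

Locally write $g_K=a_K\,e_1\wedge\dots\wedge e_p$, where $(e_i)$ is a holomorphic frame of $\cG(l)$. The form $\beta=\ddb\log\sum|a_K|^2$ is well defined on $U$. It is the pull-back of the Fubini-Study form by the map $[g_K]$. Use the local identifications of Step 4 to define $u_j$ by the same formula as $u$, with $h_j$ in place of $h$. Then $u_j\to u$ uniformly. By \eqref{gauss},
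\begin{equation}\label{uj}
\ddb u_j\wedge\omega_j^{m-1}=\beta\wedge\omega_j^{m-1}-\kappa_0\,\omega_j^m+\nu_j,\qquad\kappa_0=\frac{p(\lambda+ml)}m,
\end{equation}
where $\nu_j=\eta_j\wedge\omega_j^{m-1}\ge0$. All the other terms converge as distributions. So $\nu_j$ converges weakly to the positive measure
\[
\nu=\ddb u\wedge\omega_\infty^{m-1}-\beta\wedge\omega_\infty^{m-1}+\kappa_0\,\omega_\infty^m,
\]
which is globally defined on $U$. We claim that
\begin{equation}\label{mass}
\int_U\beta\wedge\omega_\infty^{m-1}+\nu(U)\le\kappa_0\int_U\omega_\infty^m .
\end{equation}

Choose polynomials $P_i$ of a common degree $d$ whose zero set in $W$ is $W\setminus U$. Put $\psi=\log\sum|P_i|^2$, using the limit metric on $\cO_W(d)$. The same formula on $X_j$ gives functions $\psi_j\to\psi$ with $\ddb\psi_j\ge-d\,\omega_j$. For $\epsilon>0$ let $v=u+\epsilon\psi$ and $v_j=u_j+\epsilon\psi_j$. Since $u$ is bounded above, each set $\{v\ge-A\}$ is compact in $U$.

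Let $\gamma$ be a smooth convex function with $\gamma=0$ on $(-\infty,-A]$ and $\gamma'=1$ on $[1-A,\infty)$. By convexity and \eqref{uj}, we have locally
\[
\ddb\gamma(v_j)\wedge\omega_j^{m-1}\ge\gamma'(v_j)\big(\beta\wedge\omega_j^{m-1}+\nu_j-(\kappa_0+\epsilon d)\,\omega_j^m\big).
\]
The functions $\gamma(v_j)$ and $\gamma'(v_j)$ converge uniformly. So the inequality passes to the limit, and the limit inequality holds on all of $U$. Test it against a cutoff function which equals one near $\{v\ge-A\}$. The left side gives zero, and hence
\[
\int_U\gamma'(v)\big(\beta\wedge\omega_\infty^{m-1}+\nu\big)\le(\kappa_0+\epsilon d)\int_U\omega_\infty^m .
\]
Letting $A\to\infty$ and then $\epsilon\to0$ proves \eqref{mass}.

To evaluate the integrals, take a resolution of $W$ which is an isomorphism over $U$ and on which $[g_K]$ becomes a morphism. There $\beta$ is smooth and semipositive, and $\omega_\infty$ differs from $\omega_{\FS}$ by $\ddb$ of a continuous function. Products of positive currents with bounded potentials put no mass on proper analytic subsets, and their total masses are cohomological \cite{BT}. So we may replace $\omega_\infty$ by $\omega_{\FS}$ in both integrals. A general complete intersection curve in $W$ is contained in $U$. Therefore
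\[
\int_U\omega_\infty^m=(2\pi)^mL^m,\qquad\int_U\beta\wedge\omega_\infty^{m-1}=(2\pi)^m(\deg\cG+plL^m).
\]
Since $\lambda=m\mu/L^m$, inequality \eqref{mass} becomes
\begin{equation}\label{slope}
0\le\nu(U)\le(2\pi)^m(p\mu-\deg\cG).
\end{equation}
As $\cF$ has slope $\mu$, it is semistable.

Suppose now that $\deg\cG=p\mu$. Then $\nu=0$, so the mass of $\nu_j$ on compact sets tends to zero. In the coordinates of (P2), $\omega_j$ is bounded below and $H_j^{\pm1}$ is bounded. Hence $\nu_j$ dominates a fixed multiple of $|\bar\partial\pi_j|^2$ times Lebesgue measure, where $\pi_j$ is the matrix of the $h_j$-orthogonal projection onto $\cG$. The matrices $\pi_j$ converge uniformly to the $h$-orthogonal projection $\pi$. It follows that $\bar\partial\pi=0$ weakly, so $\pi$ is holomorphic on $U$.

Since $W$ is normal and $\cE$ is reflexive, $\pi$ extends to an idempotent endomorphism of $\cE$. Its image is the saturation of $\cG$ in $\cE$. Every saturated subsheaf of $\cE$ arises from such a $\cG$, namely from its intersection with $\cF$. Thus every saturated subsheaf of $\cE$ of slope $\mu$ is a direct summand. By induction on the rank, $\cE$ is polystable. This proves (4).

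\medskip
\noindent\textbf{Step 6: Uniformity of $k$.}
By Step 5, applied also to $E_j^*$, the sheaves $\cF$ and $\cF'$ are semistable. Their Hilbert polynomials belong to the finite list in Lemma \ref{bounded}. By (B2), their Castelnuovo-Mumford regularity is at most some $k_0\ge k_*$ depending only on $m,D,r,Y$.

For $l\ge k_0$, the sheaf $\cF(l)$ is globally generated and $h^0(W,\cF(l))=P(l)=\dim M_l$. Since $M_l\subset H^0(W,\cF(l))$, the two spaces are equal. The same holds for $\cF'$. So every $k\ge k_0$ is admissible, and the proof is complete.
\end{proof}

\end{document}
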